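\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\NC}{\mathcal{N}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Dimensions of Hilbert schemes of threefolds]{Dimensions of Hilbert schemes of points on threefolds via Kleinian singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that the Hilbert scheme of $n$ points on a smooth complex threefold has the expected dimension $3n$ for all $n\leq 66$. By an example of Iarrobino, this fails for $n\geq 78$. The result rests on an upper bound for the dimension of Hilbert--Samuel strata, valid for every $n$, which we obtain by degenerating to modules over a Kleinian singularity. The same bound gives the exact dimension of the locus of punctual schemes of large order, for infinitely many orders and lengths. In particular, Iarrobino's example is optimal among schemes lying on no surface of multiplicity at most five. As a corollary, for $n\leq 65$ we find the leading term of the Hirzebruch class of the Hilbert scheme and bound the degrees of the exponents in its generating series.
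\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $X$ be a smooth connected complex quasi-projective variety of dimension $d$, and let $X^{[n]}$ be its Hilbert scheme of $n$ points, with the reduced structure. The closure of the locus of $n$ distinct points is the {\it smoothable component} $X^{[n]}_{\rm sm}$, of dimension $dn$. For curves and surfaces there is no other component. From dimension three on, schemes concentrated at a single point can move in much larger families, and even the dimension of $X^{[n]}$ is unknown in general.

Many invariants of $X^{[n]}$ are governed by the {\it punctual Hilbert schemes} ${\rm Hilb}^n_{\C^d,0}$, through the exponents $\alpha_k\in K_0(var/\C)$ of the Euler product
\begin{equation}\label{Euler}
1+\sum_{n\geq 1}\left[{\rm Hilb}^n_{\C^d,0}\right]\cdot t^n=\prod_{k\geq 1}(1-t^k)^{-\alpha_k}.
\end{equation}
This was shown in \cite{GLM} for Grothendieck classes, and by Cappell, Maxim, Ohmoto, Sch\"urmann and Yokura \cite{CMOSY} for the push-forwards of Hirzebruch classes to the symmetric products. For surfaces one has $\alpha_k=[\C]^{k-1}$, and these formulae become explicit. For threefolds no formula for $\alpha_k$ is known. The first thing one would like to know about it is its size, which is controlled by the dimension of
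$$H_n:={\rm Hilb}^n_{\C^3,0}.$$

\medskip

From now on $d=3$. Iarrobino \cite{I1} discovered that $\dim X^{[n]}>3n$ for large $n$, and the order of growth of this dimension is $n^{4/3}$ by \cite{BI}. In \cite{I2} he found a $235$-dimensional family of schemes of length $78$. This is still the smallest length at which $X^{[n]}$ is known to have dimension greater than $3n$, or even to be reducible; see \cite{GGGL} for further families of this kind. In the other direction, $X^{[n]}$ is irreducible, hence of dimension $3n$, for $n\leq 11$ by \cite{DJNT}. Recent preprints of Micha\l ek, listed in \cite{GL}, address lengths up to $21$.

Our main result closes most of this gap for the dimension.

\begin{theorem}\label{thm1}
Let $X$ be a smooth connected complex quasi-projective threefold. Then
$$\dim X^{[n]}=3n\qquad\text{for all } n\leq 66.$$
For $n\leq 65$ the smoothable component is the only irreducible component of this dimension. For $66\leq n\leq 80$ one has $\dim X^{[n]}\leq 4n-66$.
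\end{theorem}

Thus the first $n$ with $\dim X^{[n]}>3n$ lies between $67$ and $78$, and $235\leq\dim X^{[78]}\leq 246$. The proof uses no computer and no classification of algebras. For the un-normalized Hirzebruch classes $T_{y*}$ of \cite{BSY} we obtain:

\begin{cor}\label{cor1}
For $2\leq n\leq 65$, the component of highest degree of $T_{y*}(X^{[n]})$ is $(1+y)^{3n}\,[X^{[n]}_{\rm sm}]$, and the polynomial $\chi_{-y}(\alpha_n)$ has degree at most $3n-4$.
\end{cor}

Theorem \ref{thm1} comes from an estimate which holds for every $n$. Put $R=\C[x,y,z]$ and $\mm=(x,y,z)$. For a function $h$, let $H(h)\subset H_n$ be the {\it Hilbert--Samuel stratum} of ideals $I$ such that the local ring $R/I$ has Hilbert function $h$.

\begin{theorem}\label{thm2}
Let $J\in H(h)\subset H_n$ be a monomial ideal. Let $A=R/(xy)$, and consider the graded $A$-module
$$M=\bigoplus_{j\geq 0}\ (xy)^j(R/J)\,\big/\,(xy)^{j+1}(R/J),$$
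with the grading induced from $R$. Then the local dimension of the stratum at $J$ satisfies
\begin{equation}\label{est}
\dim_J H(h)\ \leq\ n+\sum_{i\neq 0,1}\dim \End_A(M)_i\,.
\end{equation}
\end{theorem}

Every irreducible component of a stratum contains a monomial ideal, and the right-hand side of (\ref{est}) is a count of monomials. The estimate is attained by infinitely many of the families of compressed algebras considered in \cite{I2,GGGL}. This leads to an exact formula.

\begin{theorem}\label{thm3}
Let $r\geq 2$ and $n=\binom{2r}{3}+\ell$, with $0\leq \ell\leq r(3r-1)/2$. Then
\begin{equation}\label{exact}
\dim\{I\in H_n\ :\ I\subset\mm^{2r-2}\}\ \leq\ rn-\frac{r^2(r^2-1)}{3}\,,
\end{equation}
with equality whenever $\ell-r(r-1)$ is even and non-negative.
\end{theorem}

For $r=4$ the bound is $4n-80$. After adding $3$ for the support, it exceeds $3n$ exactly when $n\geq 78$. So among punctual schemes lying on no surface germ of multiplicity at most five, Iarrobino's length $78$ and dimension $235$ are both optimal.

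These results fall short of determining the threshold. The lengths $67\leq n\leq 77$ remain open for schemes which do lie on such a surface (see Remark \ref{limit}). Nor do we prove irreducibility, since components of dimension less than $3n$ are not excluded.

\medskip

Let us describe the strategy. Dimensions of Hilbert schemes are usually bounded by computing tangent spaces at Borel-fixed ideals, as in \cite{RS,JK}; in \cite{RS} this is done by slicing a monomial ideal along a coordinate plane. We also work at Borel-fixed ideals, but we slice along the singular surface $xy=0$. This degenerates a family of ideals into a family of $A$-modules equipped with an endomorphism. We use a tangent space only for the endomorphism and the cyclic vector. The modules themselves are controlled by Lusztig's formula \cite{L} for the dimension of nilpotent varieties, which takes the obstructions into account. The passage between Kleinian singularities and quivers is a standard form of the McKay correspondence. It is used for Hilbert schemes of singular surfaces in \cite{CGGS,CY}.

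\section{Hilbert--Samuel strata}

We identify the points of $H_n$ with the $\mm$-primary ideals $I\subset R$ of colength $n$. The Hilbert function of $R/I$ is
$$h_i=\dim\ \mm^i(R/I)/\mm^{i+1}(R/I).$$
The strata $H(h)$ form a finite partition of $H_n$ into locally closed subsets, each invariant under $\GL_3$.

\begin{defn}
Let $J\subset R$ be a monomial ideal. A monomial is {\em standard} if it is not in $J$. The ideal $J$ is {\em strongly stable} if, for every monomial $\mu$, $z\mu\in J$ implies $y\mu\in J$, and $y\mu\in J$ implies $x\mu\in J$.
\end{defn}

If $J$ is strongly stable, a standard monomial stays standard when a factor $x$ is replaced by $y$, a factor $y$ by $z$, or a factor $z$ by $1$. Hence, if $x^ay^bz^c$ is standard, then so is every $x^{a'}y^{b'}z^{c'}$ with
\begin{equation}\label{dom}
a'\leq a,\qquad a'+b'\leq a+b,\qquad a'+b'+c'\leq a+b+c.
\end{equation}

The next lemma is well known.

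\begin{lemma}\label{gin}
Every irreducible component $\Sigma$ of a stratum $H(h)$ contains a strongly stable monomial ideal.
\end{lemma}

\begin{proof}
The set $\Sigma$ is closed in $H(h)$ and invariant under the connected group $\GL_3$. Take $I\in\Sigma$. The ideal $I^*$ of lowest degree forms of $I$ is a limit of $I$ under homotheties, and it has Hilbert function $h$. So $I^*\in\Sigma$. A generic initial ideal of $I^*$ is a limit of $\GL_3$-translates of $I^*$ and again has Hilbert function $h$, so it also lies in $\Sigma$. In characteristic zero it is strongly stable; see \cite[\S\S15.8--15.9]{E}.
\end{proof}

We now describe the module $M$ of Theorem \ref{thm2}. Let $J\in H_n$ be a monomial ideal, and let $g\geq 1$ be the least integer with $(xy)^g\in J$. Write $J_j\subset A$ for the image of $J:(xy)^j$. Then
\begin{equation}\label{slices}
M\cong\bigoplus_{j=0}^{g-1}(A/J_j)(-2j).
\end{equation}
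The standard monomials form a basis of $M$, with $x^ay^bz^c$ lying in the summand $j=\min(a,b)$. On this basis vector:
\begin{enumerate}
\item[(i)] $z$ acts as in $R/J$;
\item[(ii)] $x$ acts as in $R/J$ if $a\geq b$, and by zero otherwise;
\item[(iii)] $y$ acts as in $R/J$ if $b\geq a$, and by zero otherwise.
\end{enumerate}
Multiplication by $xy$ in $R/J$ induces an $A$-linear endomorphism $w$ of $M$, of degree $2$. It presents $M$ as a graded quotient
\begin{equation}\label{pres}
M=P/F,\qquad P=A[w],\quad \deg w=2,\quad F=\bigoplus_{j\geq 0}J_jw^j .
\end{equation}

\section{Modules over Kleinian singularities}

Fix an integer $m\geq 3$ and a $\Z/m$-graded vector space $V=\bigoplus_i V_i$, with $\dim V_i=d_i$. Let $\Lambda_V$ be the variety of pairs $(u,v)$ of commuting nilpotent endomorphisms of $V$, of degrees $1$ and $-1$ respectively. This is the nilpotent variety of the cyclic quiver with $m$ vertices. We use the following special case of \cite[Theorem 12.3]{L}.

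\begin{theorem}[Lusztig]\label{Lusztig}
The variety $\Lambda_V$ has pure dimension $\sum_{i\in\Z/m}d_id_{i+1}$.
\end{theorem}

Let $\NC_n$ be the variety of triples $(\xi,\eta,\zeta)$ of commuting nilpotent $n\times n$ matrices with $\xi\eta=0$.

\begin{prop}\label{stack}
For every $n$ we have $\dim\NC_n\leq n^2$.
\end{prop}

\begin{proof}
Choose $m\geq\max(n,3)$, and grade $B=\C[u,v]$ by $\Z/m$, with $\deg u=1$ and $\deg v=-1$. Its degree zero part is the Kleinian singularity
$$B_0=\C[x,y,z]/(xy-z^m),\qquad x=u^m,\quad y=v^m,\quad z=uv.$$
A point of $\NC_n$ satisfies $\xi\eta=0=\zeta^m$, so it makes $\C^n$ into a $B_0$-module. The graded $B$-module $V=B\otimes_{B_0}\C^n$ has $V_0=\C^n$ and is generated by $V_0$, and $u,v$ act nilpotently on it. Moreover $d_i\leq 2n$, because for $0<i<m$ the $B_0$-module $B_i$ is generated by $u^i$ and $v^{m-i}$.

It follows that $\NC_n$ is covered by the images of finitely many morphisms
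$$\Lambda_V^\circ\to\NC_n,\qquad (u,v)\mapsto (u^m,v^m,uv)|_{V_0},$$
where $\Lambda^\circ_V\subset\Lambda_V$ is the open subset on which $V_0=\C^n$ generates $V$. The group $\prod_{i\neq 0}\GL(V_i)$ preserves the fibers of this morphism. It acts freely on $\Lambda_V^\circ$, since a module automorphism which fixes a set of generators is the identity. By Theorem \ref{Lusztig}, the image has dimension at most
$$\sum_i d_id_{i+1}-\sum_{i\neq 0}d_i^2\ =\ n^2-\frac12\sum_i(d_i-d_{i+1})^2\ \leq\ n^2 .$$
\end{proof}

\section{Proof of the main result}

\subsection{Proof of Theorem \ref{thm2}}
Let $\Sigma$ be an irreducible component of $H(h)$ containing $J$. Let $\widehat\Sigma$ be the variety of tuples $(\xi,\eta,\zeta,e)$, where $\xi,\eta,\zeta$ are commuting $n\times n$ matrices and $e\in\C^n$ is a cyclic vector whose annihilator belongs to $\Sigma$. This is a principal $\GL_n$-bundle over $\Sigma$, so it is irreducible of dimension $\dim\Sigma+n^2$.

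\medskip\noindent{\it Step 1: the degeneration.}
Let $\WC$ be the closure, in the affine space of all tuples $(\xi,\eta,\zeta,\omega,e,t)$ with $\omega$ a matrix and $t\in\C$, of the set
$$\left\{(\xi,\eta,\zeta,\,t^{-1}\xi\eta,\,e,\,t)\ :\ (\xi,\eta,\zeta,e)\in\widehat\Sigma,\ t\neq 0\right\}.$$
It is irreducible of dimension $\dim\Sigma+n^2+1$. The following closed conditions hold on this set, and hence on all of $\WC$. The four matrices commute, the first three are nilpotent, $\xi\eta=t\omega$, and for every $i$
\begin{equation}\label{rank}
\dim\ {\rm span}\left\{\xi^a\eta^b\zeta^c\omega^je\ :\ a+b+c+2j\geq i\right\}\ \leq\ \sum_{k\geq i}h_k\ =\ \dim M_{\geq i}.
\end{equation}

For $t\neq 0$, identify $R/J$ with $\C^n$ by the basis $t^{-\min(a,b)}x^ay^bz^c$, where $x^ay^bz^c$ runs over the standard monomials. This gives a point
$$p_t=(x,y,z,t^{-1}xy,1,t)\in\WC .$$
The matrices of $z$ and $t^{-1}xy$ do not depend on $t$. A non-zero entry of the matrix of $x$ equals $1$ if its source has $a\geq b$, and equals $t$ otherwise; symmetrically for $y$. So $p_t$ has a limit $p_0\in\WC$ as $t\to 0$. By (i)--(iii), this limit is the $A$-module $M$ with the endomorphism $w$ and the vector $1$.

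The hypersurface $\WC_0=\WC\cap\{t=0\}$ has dimension $\dim\Sigma+n^2$ at $p_0$. Forgetting $\omega$ and $e$ defines a morphism $\WC_0\to\NC_n$. Its fiber through $p_0$ is a closed subset
$$\Phi\subset\End_A(M)\times M$$
containing $(w,1)$. The theorem on fiber dimension gives $\dim\Sigma+n^2\leq\dim\NC_n+\dim_{(w,1)}\Phi$. By Proposition \ref{stack},
\begin{equation}\label{fiber}
\dim\Sigma\ \leq\ \dim_{(w,1)}\Phi\ \leq\ \dim T_{(w,1)}\Phi .
\end{equation}

\medskip\noindent{\it Step 2: the tangent space of the fiber.}
In the notation of (\ref{pres}), each pair $(\omega,e)\in\End_A(M)\times M$ defines an $A$-linear map
$$\epsilon_{\omega,e}:P\to M,\qquad w^j\mapsto\omega^je.$$
The map $\epsilon:=\epsilon_{w,1}$ is the projection, with kernel $F$. For a tangent vector $(\dot\omega,\dot e)$ to $\End_A(M)\times M$ at $(w,1)$, let $\dot\epsilon:P\to M$ be the corresponding derivative of $\epsilon_{\omega,e}$. It is $A$-linear. Differentiating the identities $\epsilon_{\omega,e}(1)=e$ and $\epsilon_{\omega,e}\circ w=\omega\circ\epsilon_{\omega,e}$ gives
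\begin{equation}\label{der}
\dot\epsilon(1)=\dot e,\qquad \dot\epsilon\circ w-w\circ\dot\epsilon=\dot\omega\circ\epsilon .
\end{equation}

Suppose that $(\dot\omega,\dot e)$ is tangent to $\Phi$. Take $f\in F_i$, and choose $f_1,\dots,f_N\in P_{\geq i}$ which $\epsilon$ maps to a basis of $M_{\geq i}$. By (\ref{rank}), the product
$$\epsilon_{\omega,e}(f_1)\wedge\dots\wedge\epsilon_{\omega,e}(f_N)\wedge\epsilon_{\omega,e}(f)$$
vanishes on $\Phi$. We differentiate it and use $\epsilon(f)=0$ to get
\begin{equation}\label{tan}
\dot\epsilon(F_i)\subset M_{\geq i}\qquad\text{for all } i.
\end{equation}

Let $T$ be the vector space of all pairs $(\dot\omega,\dot e)$ satisfying (\ref{tan}). Give $\End_A(M)_{k+2}\oplus M_k$ the degree $k$. For a pair of degree $k$ the map $\dot\epsilon$ is homogeneous of degree $k$, so $T$ is a graded subspace. For $k\geq 0$ we simply use
$$\dim T_k\leq\dim\End_A(M)_{k+2}+\dim M_k .$$
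For a pair in $T_k$ with $k<0$, condition (\ref{tan}) says that $\dot\epsilon(F)=0$. Hence $\dot\epsilon=\nu\circ\epsilon$ for a unique $\nu\in\End_A(M)_k$. By (\ref{der}), $\nu$ determines the pair $(\dot\omega,\dot e)$. Therefore
$$\dim T_k\leq\dim\End_A(M)_k\qquad\text{for } k<0.$$
Summing over $k$ and using (\ref{fiber}), we obtain (\ref{est}). \hfill$\square$

\begin{example}\rm
For $J=(x,y,z^n)$ with $n\geq 2$ we have $M=\C[z]/(z^n)$, and (\ref{est}) gives $2n-2$. This is the dimension of the locus of curvilinear schemes.
\end{example}

\subsection{Counting endomorphisms}
Let $J\in H_n$ be strongly stable, with Hilbert function $h$. For $0\leq j<g$, let $K_j\subset M$ be the submodule annihilated by $J_j$. It is spanned by standard monomials. Put
$$k_j:=\#\{\text{monomials in } K_j \text{ of degree different from } 2j \text{ and } 2j+1\}.$$
By (\ref{slices}) we have $\End_A(M)_i=\bigoplus_j(K_j)_{2j+i}$. So Theorem \ref{thm2} reads
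\begin{equation}\label{count}
\dim_JH(h)\ \leq\ n+k_0+\dots+k_{g-1}.
\end{equation}

\begin{lemma}\label{neg}
Let $j<g$. No monomial $\mu=x^ay^bz^c$ with $a\leq j$ and $\deg\mu<2j$ lies in $K_j$.
\end{lemma}

\begin{proof}
Let $s\geq 1$ be minimal with $(xy)^jz^s\in J$. Then $z^s\in J_j$, and $x^jy^jz^{s-1}$ is standard. By (\ref{dom}) the monomial $z^s\mu$ is standard too, so it is non-zero in $M$.
\end{proof}

\begin{lemma}\label{kappa}
Assume that $g\geq 3$, and let $\kappa$ be the number of monomials in $K_2$ of degree at least $6$. Then $\kappa\leq\max\{19,\ n-46\}$.
\end{lemma}

\begin{proof}
We use (\ref{dom}) throughout. If $x^2y^3$ is standard, then so are the $46$ monomials of degree at most $5$ which are not divisible by $x^3$, and $\kappa\leq n-46$. So assume that $x^2y^3\in J$, that is, $y\in J_2$.

Let $\Omega$ be the set of standard monomials $x^ay^bz^c$ of degree at least $7$ with $b>a$. For $\mu\in\Omega$ we have $y\cdot(\mu/y)=\mu$ in $M$, by (iii). Thus $\mu/y$ is a standard monomial of degree at least $6$ which is not in $K_2$. Since $x^2y^2$ is standard, so are the $31$ monomials of degree at most $4$ not divisible by $x^3$. Altogether
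$$n\geq 31+h_5+|\Omega|+\kappa .$$
This gives $\kappa\leq n-46$, unless
\begin{equation}\label{small}
h_5+|\Omega|\leq 14.
\end{equation}
It remains to show that (\ref{small}) implies $\kappa\leq 19$.

As $x^2y^3\in J$, a standard monomial $x^ay^b$ of degree at least $5$ has $a\leq 1$. Let $p\leq 2$ be the number of standard monomials of degree $5$ not divisible by $z$. Dividing a standard monomial of degree $6$ by $z$ if possible, and by $y$ otherwise, we see that
\begin{equation}\label{h6}
h_6\leq h_5+p.
\end{equation}
Let $s\geq 1$ be minimal with $x^2y^2z^s\in J$. Since $z^s$ annihilates $K_2$, for each fixed $(a,b)$ at most $s$ of the monomials $x^ay^bz^c$ lie in $K_2$.

\smallskip\noindent{\it Case $s=1$.}
Each pair $(a,b)$ contributes at most one monomial to $\kappa$. If it contributes one, then either $a+b\leq 6$ and $x^ay^bz^{6-a-b}$ is standard, or $a+b\geq 7$ and $x^ay^b\in\Omega$. By (\ref{small}) and (\ref{h6}), $\kappa\leq h_6+|\Omega|\leq 16$.

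\smallskip\noindent{\it Case $s\geq 2$.}
Now $x^2y^2z$ is standard, so at least $12$ standard monomials of degree $5$ are divisible by $z$. Write $h_5=12+q$. Then $p\leq q$ and $q+|\Omega|\leq 2$. Also $s\leq 3$, because otherwise $x^2y^2z^3$ is standard and $\Omega$ contains $yz^6$, $y^2z^5$ and $y^3z^4$. We divide the monomials counted by $\kappa$ into three groups.

First, at most $s\leq 3$ of them are powers of $z$.

Second, $h_6\leq 12+2q$ by (\ref{h6}), and $z^6$ is standard if $h_6>0$. So there are at most $11+2q$ standard monomials of degree $6$ other than $z^6$.

Third, consider the standard monomials $x^ay^bz^c$ of degree at least $7$ which are not powers of $z$. Those with $b>a$ form $\Omega$. Those with $a>b$ inject into $\Omega$ by exchanging $a$ and $b$. Those with $a=b\geq 1$ inject into $\Omega\setminus\{yz^6\}$ by multiplication with $y/x$. There is at most one of the last kind, because $|\Omega|\leq 2$ and $yz^6\in\Omega$ whenever $\Omega\neq\emptyset$. So this group has at most $2|\Omega|+1$ elements.

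In total, $\kappa\leq 15+2(q+|\Omega|)\leq 19$.
\end{proof}

\begin{prop}\label{punctual}
For $2\leq n\leq 80$ we have
$$\dim H_n\leq\max\{3n-4,\ 4n-69\}.$$
\end{prop}

\begin{proof}
By Lemma \ref{gin}, it suffices to bound the right-hand side $D$ of (\ref{count}) for every strongly stable $J\in H_n$. Note that $k_0\leq n-1-h_1$.

If $g=1$, then $D\leq 2n-2\leq 3n-4$. If $g\geq 2$, then $xy$ is standard, so $h_1=3$ and $k_0\leq n-4$. For $g=2$ this gives $D\leq 3n-4$.

Let $g\geq 3$. The $19$ monomials of degree at most $3$ other than $x^3$ are standard. By Lemma \ref{neg}, $k_1$ counts only monomials of degree at least $4$, and $x^3$ is the only monomial of degree at most $3$ which can lie in $K_2$. If $x^3\in J$, we get $k_1\leq n-19$ and $k_2\leq\kappa$. Otherwise we get $k_1\leq n-20$ and $k_2\leq\kappa+1$. In both cases
\begin{equation}\label{three}
n+k_0+k_1+k_2\leq 3n-23+\kappa .
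\end{equation}
For $g=3$ the claim now follows from Lemma \ref{kappa}.

If $g=4$, then $x^3y^3$ is standard, and so are the $74$ monomials of degree at most $6$ not divisible by $x^4$. None of them is counted by $k_3$, by Lemma \ref{neg} and the definition of $k_3$. Of these monomials, $52$ have degree at most $5$. Hence $k_3\leq n-74$ and $\kappa\leq n-52$. By (\ref{three}), $D\leq 5n-149$, which is at most $4n-69$ for $n\leq 80$.

Finally, $g\geq 5$ would make $x^4y^4$ standard, which forces $n\geq 145$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
For a partition $(n_1,\dots,n_l)$ of $n$, the cycles $\sum n_i[p_i]$ with distinct $p_i\in X$ form a stratum of dimension $3l$ in the symmetric product $X^{(n)}$. The fiber of the Hilbert--Chow morphism over such a cycle is $\prod_iH_{n_i}$. So the preimage of the stratum in $X^{[n]}$ has dimension
$$3n+\sum_{i=1}^l\delta(n_i),\qquad\text{where }\ \delta(k):=\dim H_k+3-3k.$$
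Clearly $\delta(1)=0$. By Proposition \ref{punctual}, $\delta(k)\leq -1$ for $2\leq k\leq 65$, and $\delta(k)\leq k-66$ for $66\leq k\leq 80$.

For $n\leq 65$, every piece other than the irreducible locus of distinct points therefore has dimension less than $3n$. For $66\leq n\leq 80$, at most one part is $\geq 66$, so every piece has dimension at most $3n+(n-66)$. \hfill$\square$

\begin{remark}\rm\label{limit}
The number $66$ is the limit of this argument. The ideal
$$J=(y,z)^8+x(y,z)^6+x^2(y,z)^4+(x^3)$$
is strongly stable of colength $67$, and $(k_0,k_1,k_2)=(63,48,21)$. Here (\ref{count}) gives $199$, whereas $198$ would be needed. This does not mean that a family of dimension $199$ exists.
\end{remark}

\section{Iarrobino's families}

In this section $r\geq 2$. We first bound the dimension of a stratum in terms of its order and length, with no restriction on the Hilbert function in higher degrees.

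\begin{prop}\label{order}
Suppose that the ideals in $H(h)\subset H_n$ are contained in $\mm^{2r-2}$, and that $h_{2r-2}<r(3r-1)/2$. Then
$$\dim H(h)\leq rn-\frac{r^2(r^2-1)}{3}.$$
\end{prop}

\begin{proof}
Let $J\in H(h)$ be strongly stable. There are exactly $r(3r-1)/2$ monomials of degree $2r-2$ not divisible by $x^r$. By (\ref{dom}), all of them would be standard if $(xy)^{r-1}$ were standard. Hence $(xy)^{r-1}\in J$, and $g=r-1$.

We claim that for $j<g$ no monomial $\mu=x^ay^bz^c$ of degree less than $2j$ lies in $K_j$. For $a\leq j$ this is Lemma \ref{neg}. Let $a>j$, so that $a>b$. Strong stability gives $x^{2g-j}y^j\in J$, that is, $x^{2g-2j}\in J_j$. By (ii), the product $x^{2g-2j}\cdot\mu$ in $M$ is the same as in $R/J$. It has degree less than $2g$, so it is non-zero. This proves the claim.

All $\binom{2j+4}{3}$ monomials of degree at most $2j+1$ are standard, and by the claim none is counted by $k_j$. So (\ref{count}) yields
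$$\dim_JH(h)\ \leq\ rn-\sum_{j=0}^{r-2}\binom{2j+4}{3}\ =\ rn-\frac{r^2(r^2-1)}{3}.$$
We conclude by Lemma \ref{gin}.
\end{proof}

The matching lower bound is a count of equations; compare \cite{I2,GGGL}.

\begin{prop}\label{sharp}
Let $0\leq k<r(r+1)/2$. Let $h$ agree with the Hilbert function of $R$ in degrees below $2r-2$, and put
$$h_{2r-2}=r(r-1)+k,\qquad h_{2r-1}=k,\qquad h_i=0\ \text{ for } i\geq 2r.$$
Then $H(h)$ is non-empty, of pure dimension
\begin{equation}\label{value}
r^3(r-1)+2rk\ =\ rn-\frac{r^2(r^2-1)}{3},\qquad\text{where }\ n=\binom{2r}{3}+r(r-1)+2k.
\end{equation}
\end{prop}

\begin{proof}
List the monomials in $x,y$ as $\mu_1,\mu_2,\dots$ in order of non-decreasing degree. In degree $i$, take the monomials $\mu_az^{i-\deg\mu_a}$ with $a\leq h_i$. Since $h_{2r-1}\leq h_{2r-2}$, the resulting set is closed under division. Its complement spans an ideal in $H(h)$.

An ideal $I\in H(h)$ lies between $\mm^{2r}$ and $\mm^{2r-2}$. It is therefore given by a subspace of $R_{2r-2}\oplus R_{2r-1}$, whose projection $U$ to $R_{2r-2}$ and intersection $U'$ with $R_{2r-1}$ have dimensions
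$$\dim U=r^2-k,\qquad \dim U'=r(2r+1)-k.$$
All subspaces with these two invariants form a vector bundle over a product of two Grassmannians, with fiber ${\rm Hom}(U,R_{2r-1}/U')$. Its total space is smooth, of dimension
$$(r^2-k)(r^2-r+k)+(2r^2+r-k)k+(r^2-k)k .$$
A subspace defines an ideal if and only if the multiplication $R_1\otimes U\to R_{2r-1}/U'$ is zero. Locally, this is given by $3(r^2-k)k$ equations. Subtracting, we find that every component of $H(h)$ has dimension at least $r^3(r-1)+2rk$. The identity (\ref{value}) is a direct calculation, and Proposition \ref{order} gives the opposite inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The locus in (\ref{exact}) is the union of the strata whose ideals lie in $\mm^{2r-2}$, and these have $h_{2r-2}\leq\ell$. Proposition \ref{order} applies to each of them, unless $h_{2r-2}=\ell=r(3r-1)/2$. In that case the stratum is the Grassmannian of $\ell$-dimensional quotients of $R_{2r-2}$. Its dimension is
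$$\ell\,(2r^2-r-\ell)\ =\ r\ell+\ell\,(2r(r-1)-\ell)\ \leq\ r\ell+r^2(r-1)^2\ =\ rn-\frac{r^2(r^2-1)}{3}.$$
This proves (\ref{exact}). If $\ell=r(r-1)+2k$ with $k\geq 0$, then $k\leq r(r+1)/4$, and equality follows from Proposition \ref{sharp}.
\end{proof}

\begin{example}\rm
For $r=4$ and $k=5$ we recover Iarrobino's Hilbert function
$$(1,3,6,10,15,21,17,5),$$
of length $78$. Its whole stratum has pure dimension $232$. Moving the support gives the $235$-dimensional family of \cite{I2}.
\end{example}

\section{Hirzebruch classes}

It remains to prove Corollary \ref{cor1}. In this section $y$ is the parameter of the Hirzebruch class. Recall from \cite{BSY} that the transformation
$$T_{y*}:K_0(var/Z)\to H^{BM}_{even}(Z)\otimes\mathbb{Q}[y]$$
is additive and commutes with proper push-forward. For $Z$ smooth of pure dimension $N$, the component of highest degree of $T_{y*}(Z)$ is $(1+y)^N[Z]$.

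Let $2\leq n\leq 65$, and let $\widetilde Z\to X^{[n]}_{\rm sm}$ be a resolution of singularities. By Theorem \ref{thm1}, the class
$$[id_{X^{[n]}}]-[\widetilde Z\to X^{[n]}]$$
is a combination of varieties of dimension less than $3n$, which can be taken smooth and proper over $X^{[n]}$. These contribute only to homological degrees below $6n$. This gives the first assertion.

For the second, write $\chi_{-y}(\alpha_k)=\sum_pa_{k,p}\,y^p$. Since $\chi_{-y}$ is a homomorphism of pre-lambda rings (see \cite{GLM,CMOSY}), formula (\ref{Euler}) becomes
$$1+\sum_{n\geq 1}\chi_{-y}(H_n)\cdot t^n=\prod_{k,p}(1-y^pt^k)^{-a_{k,p}}.$$
We have $\alpha_1=1$. Assume inductively that $\deg\chi_{-y}(\alpha_k)\leq 3k-3$ for all $k<n$. The difference $\chi_{-y}(H_n)-\chi_{-y}(\alpha_n)$ comes from products of at least two monomials $y^pt^k$ with $p\leq 3k-3$, so it has degree at most $3n-6$. By Proposition \ref{punctual}, $\deg\chi_{-y}(H_n)\leq\dim H_n\leq 3n-4$. Hence $\deg\chi_{-y}(\alpha_n)\leq 3n-4$. \hfill$\square$

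\end{document}
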